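# On extreme zeros of matching polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_1\ge\lambda_2\ge\dots$ be the zeros of the matching polynomial of a vertex-transitive graph on $n$ vertices. We prove that, on the scale $n^{-2/3}$, the largest of them converge to the zeros of the Airy function whenever the graph is high-dimensional in a simple spectral sense. The Hermite polynomials are the case of complete graphs. The theorem also covers hypercubes, transitive expanders of large degree, and spread-out tori in every dimension above six. For tori it gives the finite-size scaling law of the monomer–dimer model at the Yang–Lee edge.

**Keywords:** matching polynomials, orthogonal polynomials, zeros, Airy function, Yang–Lee edge

**2020 Mathematics Subject Classification:** 05C31, 33C45, 82B27

## 1. Introduction

The matching polynomial of a graph $G$ on $n$ vertices is
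$$\mu(G,x)=\sum_k(-1)^km_k\,x^{n-2k},$$
where $m_k$ is the number of sets of $k$ disjoint edges. Complete graphs give the Hermite polynomials, complete bipartite graphs the Laguerre polynomials, and paths and cycles the Chebyshev polynomials. We denote the zeros of $\mu(G,x)$ by $\lambda_1\ge\lambda_2\ge\dots$, and those of the Airy function by $0>a_1>a_2>\dots$. The following two results are classical.

**Theorem 1** (Heilmann and Lieb [11]). *The zeros of $\mu(G,x)$ are real, and those of $\mu(G-v,x)$ interlace them. If the maximum degree is $d\ge2$, then $|\lambda_j|\le2\sqrt{d-1}$.*

**Theorem 2** (see [17, §§6.32, 8.22]). *Let $G$ be $K_n$ or $K_{n/2,n/2}$, and let $d$ be its degree. For fixed $j$ and $n\to\infty$,*
$$\lambda_j=\sqrt d\,\big(2+(a_j+o(1))\,n^{-2/3}\big).\tag1$$

Krasikov [12] determined the order of the second term for the extreme zeros of all Laguerre and Jacobi polynomials, uniformly in the parameters. He conjectured that its constant is always the Airy one, and expected results of this precision to hold more generally. His method, like the classical ones, rests on a differential equation. No such equation is available for a general graph. There the known limit theorems describe the global distribution of the zeros [1, 2, 8] and do not resolve individual ones.

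The same question arises in statistical physics, since $\mu$ is the monomer–dimer partition function and its extreme zeros form the Yang–Lee edge [13]. Fisher [7] predicted that this edge has mean-field behaviour above six dimensions, which suggests an Airy profile in finite volume; see [6] for numerical work on the exponent. The Airy profile is known in exactly solvable cases, such as Theorem 2 and the Curie–Weiss model [14]. Scaling limits on high-dimensional tori were obtained recently for percolation [3] and for the weakly coupled $|\varphi|^4$ model [16]; see also [15]. We know of no such result at the Yang–Lee edge.

We show here that the Airy law needs neither a differential equation nor an explicit formula. Let $G$ be connected and vertex-transitive, of degree $d$. Let $W$ be its adjacency matrix divided by $d$, with eigenvalues $1=w_1>w_2\ge\dots\ge w_n$. Put
$$\beta(G)=\frac1n\sum_{i\ge2}\frac{w_i^2}{(1-w_i)^3},\qquad t(G)=\frac1{1-w_2}.\tag2$$
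Smallness of $\beta(G)$ is the random walk triangle condition of [4], and $t(G)$ is the relaxation time.

**Theorem 3.** *There is an absolute constant $\beta_0>0$ with the following property. Fix $0<\beta\le\beta_0$, and let $G$ run through connected vertex-transitive graphs with $n\to\infty$, $\beta(G)\le\beta$ and $t(G)=o(n^{1/3})$. Then there are real numbers $E,\kappa,b,c$, depending on $G$, with $\kappa=1+O(\beta^{2/3})+o(1)$, such that*
$$c\,e^{-bz}\,\mu\big(G,\sqrt d\,(E+\kappa z\,n^{-2/3})\big)\longrightarrow \mathrm{Ai}(z)\tag3$$
*locally uniformly in $\mathbb C$. In particular, for every fixed $j$,*
$$\lambda_j=\sqrt d\,\big(E+(\kappa a_j+o(1))\,n^{-2/3}\big),\qquad \frac{\lambda_1-\lambda_j}{\lambda_1-\lambda_2}\to\frac{a_1-a_j}{a_1-a_2}.\tag4$$

Hypercubes and Hamming graphs have $\beta(G)=O(1/d)$ and $t(G)=O(\log n)$ by [4, §2.2], so the theorem applies to them. It also applies to all transitive graphs with $w_2\le1-\gamma$, for fixed $\gamma>0$, and $d\ge\gamma^{-3}\beta_0^{-1}$. The degree may stay bounded, and short cycles are allowed.

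For tori we identify the centring and prove that the scale converges. Let $\mathbb L$ be one of two graphs on $\mathbb Z^D$: the nearest-neighbour lattice, with $D$ sufficiently large; or the lattice joining $u,v$ when $0<\|u-v\|_\infty\le\ell$, with $D\ge7$ and $\ell\ge\ell_0(D)$. Let $\mathbb T_L$ be its quotient modulo $L$. The Yang–Lee edge $\lambda_c$ of $\mathbb L$ is the supremum of $\lambda_1$ over its finite induced subgraphs.

**Theorem 4.** *There is a constant $K=K(\mathbb L)>0$ such that, for every fixed $j$ and $L\to\infty$,*
$$\lambda_j(\mathbb T_L)=\lambda_c+(Ka_j+o(1))\,L^{-2D/3}.\tag5$$

For sufficiently dense graphs all the constants are the classical ones.

**Theorem 5.** *Formula (1) holds for every sequence of vertex-transitive graphs with $t(G)=O(1)$ and $d/n^{2/3}\to\infty$.*

Some hypothesis is needed in Theorem 3: for cycles the ratio in (4) tends to $j(j-1)/2$. On tori the condition $t(G)=o(n^{1/3})$ means exactly $D>6$, the range predicted in [7]. Unlike the bounds of [12], our results are asymptotic and carry no explicit error term. We conjecture that (4) holds for transitive expanders of every degree $d\ge3$.

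The proof shows that deleting a typical long path from $G$ translates all the extreme zeros by the same amount. The Christoffel–Darboux formula then gives a functional equation for the limit, which forces it to be the Airy function. Section 2 contains the general inequalities. Theorems 3 and 5 are proved in Section 3, and Theorem 4 in Section 4.

## 2. Christoffel–Darboux Inequalities

Throughout, $G$ is connected and vertex-transitive with vertex set $V$, and $N=n^{1/3}$. In this section all constants are absolute.

For matrices, $\le$ is the entrywise order, $\preceq$ the order of quadratic forms, and $\circ$ the entrywise product. We write $\tau=\frac1n\operatorname{tr}$, $\|X\|_r=(\tau|X|^r)^{1/r}$ with $|X|=(X^TX)^{1/2}$, and $\|X\|_{HS}^2=\sum X(u,v)^2$. A matrix is *invariant* if it commutes with the automorphisms of $G$. An invariant $F\ge0$ has a common row and column sum $[F]$, which is also its operator norm. If $X$ is symmetric and invariant, then $|X|$ has constant diagonal, so every entry of $X$ is at most $\|X\|_1$ in modulus.

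Attach a variable $\xi_v$ to each vertex. For $A\subset V$ put
$$p^A=\sum_M(-1/d)^{|M|}\prod_{v\notin A\cup V(M)}\xi_v,$$
where $M$ runs over the matchings of $G-A$. Unless stated otherwise, we evaluate at $\xi_v\equiv x$. Then $p^\emptyset$ has the zeros $x_j=\lambda_j/\sqrt d$. We take $x>x_1$, so that all $p^A>0$ by Theorem 1. Define
$$g_v^A=\partial_v\log p^A,\qquad \Gamma^A(u,v)=-\partial_u\partial_v\log p^A,\qquad \chi_v^A=\sum_z\Gamma^A(v,z)=-\frac{dg_v^A}{dx}.$$
Thus $g^A_v=p^{A+v}/p^A$ for $v\notin A$, and $g^A_v=0$ for $v\in A$. An empty superscript is omitted. By transitivity
$$g_v=g=\frac1n\sum_j\frac1{x-x_j},\qquad \chi_v=\chi=\frac1n\sum_j\frac1{(x-x_j)^2}.$$
Expanding $p^A$ at a vertex $v\notin A$ gives
$$1/g_v^A=\xi_v-\sum_uW(v,u)\,g_u^{A+v}.\tag6$$

Paths are self-avoiding, and $|P|$ is the number of vertices of $P$. The last vertex of a path $Q$ is always called $q$, and $Q^-$ is the rest of $Q$, possibly empty. We write $Q\sqsubseteq P$ if $Q$ is a nonempty initial segment of $P$. Put
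$$\omega^A(P)=d^{1-|P|}(p^{A\cup P}/p^A)^2\,\mathbf 1_{P\cap A=\emptyset},\qquad \sigma^A(Q)=\omega^A(Q^-)/d .$$
If $Q\sqsubseteq P$ and $P'$ is the part of $P$ from $q$ onwards, then
$$\omega^A(P)=\sigma^A(Q)\,\omega^{A\cup Q^-}(P').\tag7$$

The identities in the first lemma are the Christoffel–Darboux formulas of Heilmann and Lieb [11]; see also [9].

**Lemma 1.** *We have*
$$\Gamma^A(u,v)=\sum_{P:u\to v}\omega^A(P),\tag8$$
$$\frac{g_v^A(x)-g_v^A(x')}{x'-x}=\sum_{P\text{ from }v}\sqrt{\omega_x^A(P)\,\omega_{x'}^A(P)}.\tag9$$
*The quantities $g_v^A$, $\omega^A(P)$ and, for $v\notin A$, $\chi_v^A/g_v^A$ are nonincreasing in $A$ and in $x$. Moreover, $0\preceq\Gamma^A\preceq\Gamma$.*

*Proof.* By (6),
$$g_v^A(\xi)-g_v^A(\xi')=g_v^A(\xi)g_v^A(\xi')\Big(\xi'_v-\xi_v+\sum_uW(v,u)\big(g_u^{A+v}(\xi)-g_u^{A+v}(\xi')\big)\Big).$$
Iteration gives (8) and (9). Since $g_v^A-g_v^{A+a}=\Gamma^A(v,a)/g_a^A\ge0$ and $\chi^A_v\ge0$, the function $g_v^A$ is monotone as claimed. So is $\omega^A(P)$, which is a product of such functions, and so is
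$$\chi_v^A/g_v^A=g_v^A\Big(1+\sum_uW(v,u)\chi_u^{A+v}\Big).$$

Near $\xi\equiv x$ we have $g_v^A=\sum_{k\ge0}\xi_v^{-k-1}(\sum_uW(v,u)g_u^{A+v})^k$. Sums and products of log-convex functions are log-convex, so $g^A_v$ is log-convex by downward induction on $A$. The Hessian of $\log g_v^A$ is $\Gamma^A-\Gamma^{A+v}$, and $\Gamma^V=0$. This proves the last claim. ∎

Differentiating the product $\omega^A(P)$, and then summing by (7) and (8), we obtain
$$-\frac d{dx}\log\omega^A(P)=2\sum_{Q\sqsubseteq P}\frac{\chi_q^{A\cup Q^-}}{g_q^{A\cup Q^-}}\le\frac{2\chi}g|P|,\tag{10}$$
$$-\frac{d\chi_v^A}{dx}=2\sum_{Q\text{ from }v}\sigma^A(Q)\frac{(\chi_q^{A\cup Q^-})^2}{g_q^{A\cup Q^-}},\tag{11}$$
where the paths avoid $A$.

From now on $x\le3$, so that $g_v^A\ge1/3$ for $v\notin A$. Hence $\sigma^A(Q)\le9\omega(Q)$, $I\le9\Gamma$, and (11) is at most $C\chi^3$. Let $\Gamma^\circ=\Gamma-g^2I$ be the off-diagonal part of $\Gamma$; then $W\le81\Gamma^\circ$. Cutting a path at a vertex $a$ gives
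$$\sum_{Q:u\to v,\ a\in Q}\omega(Q)\le9\,\Gamma(u,a)\Gamma(a,v),\qquad \sum_{Q:u\to v,\ a\in Q^-}\omega(Q)\le9\,\Gamma(u,a)\Gamma^\circ(a,v).\tag{12}$$

For a path $Q$ avoiding $B$, define
$$b^B(A,Q)=\sigma^{A\cup B}(Q)\,(1-\varrho^2),\qquad \varrho=g_q^{A\cup B\cup Q^-}/g_q^{B\cup Q^-}.$$

**Lemma 2.** *For $y\notin B$,*
$$\Gamma^{A\cup B}(y,z)=\Gamma^B(y,z)-\sum_{Q\text{ from }y}b^B(A,Q)\,\Gamma^{B\cup Q^-}(q,z),\tag{13}$$
$$0\le b^B(A,Q)\le C\omega(Q)\sum_{a\in A}\Gamma(a,q),\tag{14}$$
$$g_y^B-g_y^{A\cup B}\le3\sum_{a\in A}\Gamma(a,y),\qquad \chi_y^B-\chi_y^{A\cup B}\le C\chi\sum_{a\in A}\Gamma^2(a,y).\tag{15}$$

*Proof.* Let $\theta(P)=\omega^{A\cup B}(P)/\omega^B(P)$. Then
$$1-\theta(P)=\sum_{Q\sqsubseteq P}\big(\theta(Q^-)-\theta(Q)\big),\qquad \sigma^B(Q)\big(\theta(Q^-)-\theta(Q)\big)=b^B(A,Q).$$
Multiplying the first identity by $\omega^B(P)$ and summing with (7) and (8) gives (13). The first bound in (15) follows by deleting the vertices of $A$ one at a time. It implies (14), as $1-\varrho^2\le2(1-\varrho)$. Summing (13) over $z$ gives the second bound in (15). ∎

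Iterating (13) produces a lace expansion in the sense of Brydges and Spencer [5] and Hara and Slade [10]. The continuity argument below and the choice of $x_0$ follow the treatment of percolation in [4]. Since our graphs need not be abelian, we use a commutator estimate in place of Fourier analysis.

**Lemma 3.** *Let $\varepsilon>0$ be smaller than a suitable absolute constant, $\beta(G)\le\varepsilon^3$, and $n\ge\varepsilon^{-3}$. Define $x_0\in(x_1,3)$ by $\chi(x_0)=\varepsilon N$. For $x_0\le x\le3$,*
$$\Gamma^{-1}\succeq\chi^{-1}I+\tfrac12(I-W),\qquad g^{-2}=1+\chi^{-1}+O(\varepsilon^2),\qquad \|\Gamma^\circ\|_3\le C\varepsilon.\tag{16}$$
*Moreover, the iteration of (13) converges and gives coefficients $e(z)=e^B_{A,y}(z)$ such that*
$$\Gamma^{A\cup B}(y,\cdot)=\sum_ze(z)\Gamma^B(z,\cdot),\qquad |e(z)|\le\delta_{yz}+\sum_{a\in A}\Lambda(a,y;z).\tag{17}$$
*Here $\Lambda\ge0$, and $\Lambda^\circ(a,z)=\sum_q\Gamma^\circ(a,q)\Lambda(a,q;z)$ is an invariant matrix with $[\Lambda^\circ]\le C\varepsilon^2$.*

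*Proof.* Note that $1/d=\tau(W^2)\le1/n+8\beta(G)\le9\varepsilon^3$. For $h:V\to\mathbb R$ put
$$\mathcal E(h)=\sum_{u,v} W(u,v)(h(u)-h(v))^2,\qquad \Gamma_h(u,v)=\Gamma(u,v)|h(u)-h(v)|.$$
Let $\eta=C_0\varepsilon$, with $C_0$ to be chosen, and consider the hypothesis
$$g\le2,\qquad \|\Gamma^\circ\|_3\le\eta,\qquad \|\Gamma_h\|_{HS}^2\le\eta\,\mathcal E(h)\ \text{ for all }h.\tag{18}$$

At $x=3$, induction in (6) gives $g_v^A\le1/2$, so $\Gamma\le\sum_{j\ge0}4^{-j-1}W^j$. Therefore $\chi(3)\le1/3$, and $x_0$ exists. Also, the entries of $\Gamma^\circ$ are at most $1/d$, and $\|\Gamma^\circ\|_3^3\le1/d$. Since $I-W^j\preceq j(I-W)$, we get $\|\Gamma_h\|_{HS}^2\le\mathcal E(h)/d$. So (18) holds at $x=3$.

We shall show that, for $x\ge x_0$ and small $\eta$, (18) implies the same bounds with $3/2$ in place of $2$ and $C(\varepsilon+\eta^2)$ in place of $\eta$, where $C$ does not depend on $C_0$. Taking $C_0$ large and then $\varepsilon$ small, we obtain (18) on all of $[x_0,3]$ by continuity. The assertions of the lemma are proved along the way.

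*(i) The expansion.* By (18), $\|\Gamma\|_3\le5$. Hölder's inequality and $\tau(\Gamma^\circ)=0$ give
$$\Gamma^2(u,v),\ \Gamma^3(u,v)\le125,\qquad (\Gamma^2\Gamma^\circ)(u,v)\le\Delta:=25\eta,\qquad \tau(\Gamma^2\Gamma^\circ)\le9\eta^2.\tag{19}$$
They also give $\Gamma^2(u,v)\le9\eta$ for $u\ne v$.

For $k\ge1$ define the ladder
$$\Lambda_k(u_0,v_0;z)=\sum\ \prod_{i=1}^k\Gamma(u_{i-1},u_i)\Gamma(v_{i-1},v_i)\prod_{i=1}^{k-1}\Gamma^\circ(u_i,v_i),$$
where $u_k=v_k=z$ and the sum is over the intermediate vertices. It is symmetric in $u_0,v_0$. The $k$-th iterate of (13) contributes $(-1)^ke_k$, where
$$e_0^{A,y}=\delta_y,\qquad e_k^{A,y}=\sum_{Q\text{ from }y}b^B(A,Q)\,e_{k-1}^{Q^-,q}.$$
By (12), (14) and induction, $e_k^{A,y}(z)\le C_1^k\sum_{a\in A}\Lambda_k(a,y;z)$ with $C_1$ absolute.

Let $\mathcal SF=\Gamma^\circ\circ(\Gamma F\Gamma)$. For symmetric invariant $F\ge0$ we have $[\mathcal SF]=\tau(F\Gamma^2\Gamma^\circ)\le\Delta[F]$. Put $F_k=\mathcal S^kI$. By (19),
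$$\sum_z\Lambda_k(u,v;z)=(\Gamma F_{k-1}\Gamma)(u,v)\le125\Delta^{k-1},$$
$$\sum_{q,z}\Gamma^\circ(a,q)\Lambda_k(a,q;z)=[F_k]\le9\eta^2\Delta^{k-1}.$$
The remainder after $k$ iterations is at most $\chi\sum_ze_k(z)$, which tends to zero. This proves (17) with $\Lambda=\sum_kC_1^k\Lambda_k$ and $[\Lambda^\circ]\le C\eta^2$.

By (7) and (8), $\Gamma(v,\cdot)=g^2\big(\delta_v+\sum_uW(v,u)\Gamma^{\{v\}}(u,\cdot)\big)$. Inserting (17), we get
$$\Gamma^{-1}=g^{-2}I-J,\qquad J=W+\Pi,\qquad |\Pi(v,z)|\le\sum_uW(v,u)\Lambda(v,u;z).\tag{20}$$
The matrix $\Pi$ is symmetric and invariant, and its absolute row sums are at most $C\eta^2$. Applying (20) to a constant vector gives $g^{-2}=1+\chi^{-1}+O(\eta^2)$. In particular $g\le3/2$.

*(ii) The Dirichlet form of $\Pi$.* We claim that
$$\sum_{v,z}|\Pi(v,z)|\,(h(v)-h(z))^2\le C\eta\,\mathcal E(h).\tag{21}$$
Following the two sides of a ladder from $u_0$ to $z$, we have
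$$(h(u_0)-h(z))^2\le4(h(u_0)-h(v_0))^2+2\sum_{i,j=1}^k|h(u_{i-1})-h(u_i)|\,|h(v_{j-1})-h(v_j)|.$$
Multiply by $W(u_0,v_0)$ and the weight of the ladder, and sum over all its vertices. The first term contributes at most $9\eta\,\mathcal E(h)$ for $k=1$, and $125\Delta^{k-1}\mathcal E(h)$ for $k\ge2$.

Each term $(i,j)$ contributes at most $\Delta^{k-1}\|\Gamma_h\|_{HS}^2$. To see this, put $F_i'=\mathcal S^iW$, so that $[F'_i]\le\Delta^i$. For $i=j$ the contribution is $\operatorname{tr}(\Gamma_hF_{k-i}\Gamma_hF'_{i-1})$, and the bound is immediate. For $i<j$ it equals
$$\big\langle\Gamma_hF'_{i-1}\Gamma,\ \mathcal T^{\,j-i-1}(\Gamma F_{k-j}\Gamma_h)\big\rangle_*,$$
where
$$\langle X,Y\rangle_*=\sum_{u,v}\Gamma^\circ(u,v)X(u,v)Y(u,v),\qquad \mathcal TY=\Gamma(\Gamma^\circ\circ Y)\Gamma.$$
The operator $\mathcal T$ is self-adjoint for this form and has a nonnegative kernel. It maps the all-ones matrix to $\Gamma^2\Gamma^\circ\le\Delta$, so its norm is at most $\Delta$.

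Next, let $D_u=\operatorname{diag}\Gamma^\circ(u,\cdot)$. The norm of $\Gamma D_u\Gamma$ is the spectral radius of $\Gamma^2D_u$, whose row sums are at most $\Delta$. Applying this to each row of a matrix $X$ gives $\|X\Gamma\|_*^2\le\Delta\|X\|_{HS}^2$. The same holds for $\Gamma X$ by transposition. The total power of $\Delta$ is therefore $1+(i-1)+(j-i-1)+(k-j)=k-1$, as asserted. The case $i>j$ is symmetric.

Summing over $k$ and using (18) proves (21). Since $\Gamma^{-1}$ has row sums $\chi^{-1}$, (20) and (21) give the first inequality of (16).

*(iii) The bound on $\Gamma^\circ$.* Apart from $\chi$, the eigenvalues $\gamma_2\ge\gamma_3\ge\dots$ of $\Gamma$ satisfy $\gamma_i\le2/(1-w_i)$ by the min-max principle. If $\gamma_i>4$, then $w_i>1/2$. Hence
$$\tau(\Gamma^3\mathbf 1_{\Gamma>4})\le\chi^3/n+32\beta(G)\le33\varepsilon^3.\tag{22}$$
As $\Gamma^\circ=g^2J\Gamma$, it follows that $\|\Gamma^\circ\|_3\le C\|J\|_3+C\varepsilon\le C(\varepsilon+\eta^2)$.

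*(iv) The bound on $\Gamma_h$.* Regard $h$ as a diagonal matrix. Then $\|\Gamma_h\|_{HS}=\|[h,\Gamma]\|_{HS}$ and $[h,\Gamma]=\Gamma[h,J]\Gamma$. Write $[h,J]=Z-Z^T$, where
$$Z\delta_z=\tfrac12\sum_yJ(y,z)(h(y)-h(z))(\delta_y-\delta_z).$$
For a vector $\varphi$ put $\rho_\varphi(z)=\sum_y|J(y,z)|(\varphi(y)-\varphi(z))^2$. Then
$$\langle\varphi,Z\delta_z\rangle^2\le\rho_h(z)\rho_\varphi(z),\qquad \sum_z\rho_\varphi(z)\le C\mathcal E(\varphi).\tag{23}$$

Let $P_0$ be the spectral projection of $\Gamma$ for $(0,4]$. For $i\ge1$ let $P_i$ be that for $(2^{i+1},2^{i+2}]$, and put $\nu_i=\tau(P_i)$. By the first inequality of (16), $\mathcal E(\varphi)\le C2^{-i}\|\varphi\|^2$ on the range of $P_i$.

The sum of $\rho_\varphi(z)$ over an orthonormal basis of this range does not depend on $z$, by invariance. It is therefore at most $C2^{-i}\nu_i$, and (23) gives
$$\|P_iZ\|_{HS}^2\le C2^{-i}\nu_i\,\mathcal E(h).$$
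On the other hand, (23) and the Cauchy–Schwarz inequality give $\|P_iZ\psi\|^2\le C2^{-i}\sum_z\rho_h(z)\psi(z)^2$ for every $\psi$. Summing over an orthonormal basis of the range of $P_j$, we get
$$\|P_iZP_j\|_{HS}^2\le C2^{-i}\nu_j\,\mathcal E(h).$$
These two bounds and (22) yield
$$\sum_{(i,j)\ne(0,0)}\|\Gamma P_iZP_j\Gamma\|_{HS}^2\le C\mathcal E(h)\sum_{(i,j)\ne(0,0)}2^{i+2j}\nu_{\max(i,j)}\le C\mathcal E(h)\sum_{k\ge1}8^k\nu_k\le C\varepsilon^3\mathcal E(h).$$
The remaining block of $\Gamma[h,J]\Gamma$ has squared norm at most
$$4^4\|[h,J]\|^2_{HS}\le C\max_{u,v}|J(u,v)|\,\mathcal E(h)\le C(\varepsilon^3+\eta^2)\,\mathcal E(h).$$
The blocks are orthogonal, so the last bound of (18) improves as well. ∎

From now on we work under the assumptions of Lemma 3, and use (19) with $\eta=C_0\varepsilon$. The weights $\omega(Q)/\chi$ define a probability measure $\mathbf P$ on the paths from a fixed vertex. We denote its expectation by $\mathbf E$.

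**Lemma 4.** *For $x_0\le x\le3$,*
$$-\chi'=2g^{-3}\chi^3\,(1+O(\varepsilon^2)).\tag{24}$$
*If $1\le T\le\chi(x)$ and $\chi(x_*)=T$, then $\omega_x(P)\le C\omega_{x_*}(P)$ whenever $|P|\le T$. Consequently, for all $T\ge1$,*
$$\sum_{P\text{ from }v,\ |P|\le T}\omega(P)\le CT.\tag{25}$$

*Proof.* By (11),
$$-\frac{\chi'}{2\chi^3}=\mathbf E\Big[(\chi_q^{Q^-}/\chi)^2\,(g_q^{Q^-})^{-3}\Big].\tag{26}$$
By (12) and (19), $\mathbf E\sum_{a\in Q^-}\Gamma^2(a,q)\le9\tau(\Gamma^2\Gamma^\circ)=O(\varepsilon^2)$. Since $\Gamma\le9\Gamma^2$, (24) follows from (15).

By (24), $\int_x^{x_*}\chi\le C\int_x^{x_*}(-\chi')\chi^{-2}\le C/T$. The comparison of weights now follows from (10). It gives (25) for $T\le\chi$, and (25) is trivial for $T>\chi$. ∎

## 3. Transitive Graphs

In this section $G$ runs through a sequence as in Theorem 3, and $\varepsilon=\beta^{1/3}$. Constants may depend on $\varepsilon$. Put
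$$x(s)=x_0+s/N^2,\qquad \bar\chi^A=\frac1n\sum_v\chi_v^A.$$
Since $\chi\le(x-x_1)^{-2}$, we have $x(s)\le2+o(1)$ for fixed $s$, so the results of Section 2 apply when $s\ge0$. The symbols $\Gamma,\Lambda,\omega,\mathbf P,\mathbf E$ refer to $x=x_0$ unless stated otherwise.

The next lemma is the main step. It says that the dependence on $x$ seen at the end of a typical path is proportional to that seen at an average vertex.

**Lemma 5.** *There are numbers $c(Q)\in[0,1]$ such that $\mathbf E\,r(Q)\to0$, where*
$$r(Q)=\frac1N\sup_{0\le s\le2}\Big|\chi_q^{Q^-}(x(s))-c(Q)\,\bar\chi^{Q^-}(x(s))\Big|.$$

*Proof.* By (11), the functions $\chi_v^A(x(s))/N$ are uniformly Lipschitz in $s$. It therefore suffices to treat each fixed $x=x(s)$, provided $c(Q)$ does not depend on $s$.

*(i) Freezing the coefficients.* Between $x_0$ and $x$, the factor $\sigma^{A\cup B}(Q)$ in $b^B(A,Q)$ changes by at most $C\omega(Q)|Q|/N$, by (10). By (15), $|d\varrho/dx|\le CN\sum_{a\in A}\Gamma^2(a,q)$. Hence
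$$|b^B_x(A,Q)-b^B_{x_0}(A,Q)|\le\frac CN\,\omega(Q)\sum_{a\in A}\big(|Q|\,\Gamma(a,q)+\Gamma^2(a,q)\big).$$
By (12) and (19), the sum of this over all $Q$ from $y$ is at most $CN^{-1}\sum_a\Gamma^3(y,a)\le C|A|/N$. So (13) gives
$$\chi_y^{A\cup B}(x)=\chi_y^B(x)-\sum_Qb^B_{x_0}(A,Q)\,\chi_q^{B\cup Q^-}(x)+O(|A|).$$
By (12), (14) and (19), throughout $[x_0,3]$ we also have
$$\sum_{Q\text{ from }y}b^B(A,Q)\,|Q^-|\le C\Delta|A|\le|A|/2.\tag{27}$$
Thus the errors form a geometric series under iteration, and
$$\chi_y^{A\cup B}(x)=\sum_ze(z)\,\chi_z^B(x)+O(|A|),\tag{28}$$
where the $e(z)$ are the coefficients of (17) at $x_0$.

*(ii) Equidistribution.* Let $\varphi(z)=\chi_z^B(x)-\bar\chi^B(x)$ and $t=t(G)$. The vector $\varphi$ is orthogonal to $\mathbf 1$. Lemma 1 and (16), applied at $x$, give
$$\|\varphi\|^4=\langle\varphi,\Gamma^B\mathbf 1\rangle^2\le\langle\varphi,\Gamma\varphi\rangle\langle\mathbf 1,\Gamma\mathbf 1\rangle\le2t\|\varphi\|^2\,nN.$$
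So for every $B$ the function $h^B=|\varphi|/N$ satisfies
$$0\le h^B\le1,\qquad \frac1n\sum_zh^B(z)^2\le2t/N.$$
The same bounds hold for $\Lambda^\circ h^B$.

Let $h$ be any function with these bounds. In (8), separate the paths with at most $S$ vertices from the others, which satisfy $1\le|P|/S$. By (25) and (12),
$$(\Gamma h)(u)\le CS+\frac9S(\Gamma^2h)(u)\le CS+\frac9S\,\Gamma^4(u,u)^{1/2}\|h\|.$$
Here $\Gamma^4(u,u)\le\chi\,\tau(\Gamma^3)\le CN$. Taking $S=N(t/N)^{1/4}$, we get
$$(\Gamma h)(u)\le CN(t/N)^{1/4}.\tag{29}$$

*(iii) Splitting the path.* Let $T=\lceil N(t/N)^{1/8}\rceil=o(N)$. By (25), $\mathbf P(|Q|\le T)\to0$. For such paths put $c(Q)=0$.

Suppose $|Q|>T$. For $1\le j\le T$, let $Q'$ consist of the last $j$ vertices of $Q$, let $B$ be the rest, and let $A=Q'\setminus\{q\}$. Let $c_j$ be the point of $[0,1]$ nearest to $\sum_ze^B_{A,q}(z)$.

Averaging (15) over $y$ gives $\bar\chi^B-\bar\chi^{A\cup B}\le C|A|\chi^3/n\le C|A|$. Also $0\le\chi_q^{A\cup B}\le\bar\chi^B+Nh^B(q)$, so projecting to $[0,1]$ adds at most $Nh^B(q)$ to the error. Thus (28) and (17) give
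$$\frac1N\big|\chi_q^{Q^-}(x)-c_j\bar\chi^{Q^-}(x)\big|\le\frac{CT}N+2h^B(q)+\sum_{a\in A}\sum_z\Lambda(a,q;z)h^B(z).$$

Let $c(Q)$ be the average of $c_1,\dots,c_T$; it does not depend on $s$. Average the last inequality over $j$ and take expectations, using $\omega(Q)\le\omega(B)\omega(Q')/d$. By (12) and (29), the result is at most
$$\frac{CT}N+\frac CT\max_{B,u}\big(\Gamma h^B+\Gamma\Lambda^\circ h^B\big)(u)\le C(t/N)^{1/8}\to0.\qquad∎$$

Define the rescaled logarithmic derivatives
$$m^A(s)=N^{-2}(\log p^A)'(x(s))-Ng(x_0),\qquad m_n=m^\emptyset,$$
and put
$$y(P)=\sum_{Q\sqsubseteq P}\frac{c(Q)}{N\,g_q^{Q^-}(x_0)},\qquad R(P)=\sum_{Q\sqsubseteq P}\Big(\frac{r(Q)}N+\frac1{N^2}\Big).$$
We now show that deleting $P$ acts as a translation by $y(P)$.

**Lemma 6.** *We have $\mathbf ER\to0$. If $y(P)\le1$ and $0\le s\le1$, then*
$$|m^P(s)-m_n(s+y(P))|\le CR(P).$$

*Proof.* By (7), the probability that a random path begins with $Q$ is $\sigma(Q)\chi_q^{Q^-}/\chi\le9\omega(Q)$. Hence $\mathbf ER\le9\chi\,(\mathbf Er/N+N^{-2})\to0$.

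On $[0,2]$ we have $(m^A)'=-\bar\chi^A/N$, and $(m^A)''=O(1)$ by (11). Moreover,
$$m^Q-m^{Q^-}=-\frac{\chi_q^{Q^-}}{N^2g_q^{Q^-}},$$
and $g_q^{Q^-}$ varies by $O(1/N)$ on this interval. Put $\delta_Q=y(Q)-y(Q^-)\le3/N$. The definition of $r(Q)$ and Taylor's formula give
$$m^Q(s)=m^{Q^-}(s+\delta_Q)+O\big(r(Q)/N+N^{-2}\big),\qquad 0\le s\le 2-\delta_Q.$$
Apply this successively to the initial segments of $P$, starting with the longest. ∎

*Proof of Theorem 3.*

*(i) Compactness.* Let $s_j=N^2(x_j-x_0)<0$ and
$$f_n(s)=e^{-Ng(x_0)s}\,\frac{p(x(s))}{p(x_0)}=\prod_j\Big(1-\frac s{s_j}\Big)e^{s/s_j}.$$
Then $f_n'/f_n=m_n$ and $\sum_js_j^{-2}=\chi(x_0)/N=\varepsilon$. Hence $|f_n(s)|\le e^{\varepsilon|s|^2/2}$ on $\mathbb C$.

So every subsequence has a further subsequence along which $f_n\to f$ locally uniformly. The limit is entire, $f(0)=1$, and $f>0$ on $[0,\infty)$ by Hurwitz's theorem. Put $m=f'/f$. Since $-m_n'=\chi/N$, (24) and (16) give $m'(s)^{-2}=\varepsilon^{-2}+(4+O(\varepsilon^2))s$ for $s\ge0$. Thus, for large $s$,
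$$m(s)=-(1+O(\varepsilon^2))\sqrt s.\tag{30}$$

*(ii) A functional equation.* Fix $0<\delta\le1$ and a smooth nondecreasing function $\zeta$, equal to $0$ on $[0,\delta/2]$ and to $1$ on $[\delta,\infty)$. For every path $P$,
$$1=1-\zeta(y(P))+\sum_{Q\sqsubseteq P}\big(\zeta(y(Q))-\zeta(y(Q^-))\big).$$
Insert this into (9), with $A=\emptyset$, $x=x(s)$, $x'=x(s')$ and distinct $s,s'\in[0,1]$. Sum over the continuations of $Q$ by (7) and (9), and divide by $N$. The result is
$$\begin{aligned}\frac{m_n(s)-m_n(s')}{s'-s}={}&\varepsilon\,\mathbf E\big[(1-\zeta(y(Q)))\,\pi_s(Q)\pi_{s'}(Q)\big]\\&+\mathbf E\Big[\nu(Q)\,\pi_s(Q^-)\pi_{s'}(Q^-)\,\frac1{s'-s}\int_s^{s'}\frac{\chi_q^{Q^-}(x(u))}N\,du\Big],\end{aligned}$$
where
$$\pi_s(P)=\sqrt{\frac{\omega_{x(s)}(P)}{\omega_{x_0}(P)}}=\exp\int_0^s(m^P-m_n),\qquad \nu(Q)=\varepsilon N\,\frac{\zeta(y(Q))-\zeta(y(Q^-))}{g_q^{Q^-}(x_0)^2}.$$
We have $0<\pi_s\le1$ and $0\le\nu\le C(\delta)$. For large $n$, $\nu(Q)=0$ unless $\delta/3\le y(Q^-)\le\delta$.

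By Lemmas 5 and 6, the following replacements change the right side by $o(1)$. Replace $\pi_s(P)$ by $f_n(s+y)/(f_n(s)f_n(y))$, with $y=y(P)$. Replace the integral mean by
$$c(Q)\,\frac{m_n(s+y)-m_n(s'+y)}{s'-s},\qquad y=y(Q^-).$$
Both expectations are now integrals in $y$ against positive measures of bounded mass which do not depend on $s,s'$. Pass to weak limits along a subsequence, multiply by $f(s)f(s')$, and absorb $f(y)^{-2}$ into the measures. With
$$\mathcal K(s,s')=\frac{f'(s)f(s')-f(s)f'(s')}{s'-s},$$
we obtain finite positive measures $\rho_1,\rho_2$ such that
$$\mathcal K(s,s')=\int_{[0,\delta]}f(s+y)f(s'+y)\,\rho_1(dy)+\int_{[\delta/3,\delta]}\mathcal K(s+y,s'+y)\,\rho_2(dy).\tag{31}$$

*(iii) Solving the equation.* Let $u_1$ and $u_2$ be the masses of $\rho_1$ and $\rho_2$, and let $u_3=\int y\,\rho_2(dy)$. By (31),
$$(1-u_2)\,\mathcal K=u_1\big(f(s)f(s')+O(\delta)\big)+u_3\big((\partial_s+\partial_{s'})\mathcal K+O(\delta)\big).$$
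The vector $(1-u_2,u_1,u_3)$ is nonzero, because $u_2=1$ implies $u_3>0$. Normalize it and let $\delta\to0$ along a suitable sequence. This gives real numbers $\alpha_0,\alpha_1,\alpha_2$, not all zero, such that
$$\alpha_2(\partial_s+\partial_{s'})\mathcal K+\alpha_1\mathcal K+\alpha_0f(s)f(s')=0.$$
On multiplication by $(s'-s)/(f(s)f(s'))$ the variables separate. Hence, for some constant $\alpha$,
$$\alpha_2f''+\alpha_1f'=(\alpha_0s+\alpha)f.$$
This holds on $[0,1]$, and so on $\mathbb C$.

By (30), $m$ is not affine. Therefore $\alpha_2\ne0$, and we may take $\alpha_2=1$. The equation becomes $m'+m^2+\alpha_1m=\alpha_0s+\alpha$, so (30) gives $\alpha_0=1+O(\varepsilon^2)>0$.

Thus $e^{\alpha_1s/2}f(s)$ solves the Airy equation in the variable $(s-s_*)/\kappa_*$, where $\kappa_*=\alpha_0^{-1/3}$ and $s_*$ is real. Since $m(s)\to-\infty$, it is a multiple of the decaying solution:
$$f(s)=\text{const}\cdot e^{-\alpha_1s/2}\,\mathrm{Ai}\big((s-s_*)/\kappa_*\big).$$
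By Hurwitz's theorem, $s_j\to s_*+\kappa_*a_j$ for each $j$.

Finally, define $E$ and $\kappa$ by $x_j=E+\kappa a_j/N^2$ for $j=1,2$. Choose $b,c$ so that the two sides of (3) and their first derivatives agree at $z=0$. Along our subsequence, $\kappa\to\kappa_*$, $N^2(E-x_0)\to s_*$, and (3) and (4) hold. The initial subsequence was arbitrary, so the theorem follows. ∎

The proof also shows that $N^2(E-x_0)$ and $N^2(x_1-x_0)$ are bounded. By the asymptotics of $\mathrm{Ai}'/\mathrm{Ai}$, every subsequential limit of $m_n(s)=N(g(x(s))-g(x_0))$ satisfies
$$m(s)=\text{const}-\kappa_*^{-3/2}\sqrt{s-s_*}+O(1/s),\qquad s\to\infty.\tag{32}$$

**Remark.** Step (iii) is a converse to the identity $(\partial_s+\partial_{s'})\mathcal K=-\mathrm{Ai}(s)\mathrm{Ai}(s')$ for the Airy kernel, which was used by Tracy and Widom [18].

*Proof of Theorem 5.* Here $\beta(G)=O(1/d)$, so Theorem 3 applies. We must show that $\kappa\to1$ and $N^2(E-2)\to0$.

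From (6) and $g_vg_u^{\{v\}}=g^2-\Gamma(u,v)$ we get $g^2-xg+1=\tau(W\Gamma^\circ)$. By (7) and (8), $\Gamma^\circ\le g^2W\Gamma$. So (16) gives
$$0\le g+1/g-x\le C\tau(W\Gamma W)\le C(\chi/n+1/d).$$
For fixed $s\ge0$ this reads
$$N^2(x_0-2)+s=\frac{N^2(g-1)^2}g+O\big((1+s)^{-1/2}\big)+o(1),\qquad g=g(x(s)).$$
Subtract the cases $s=1$ and $s=0$. As $m_n(1)$ is bounded and bounded away from zero, $N(g(x_0)-1)$ is bounded. Hence so is $N^2(x_0-2)$. Pass to a subsequence along which the latter tends to $\alpha$. By (32), for some constant $\alpha'$,
$$\alpha+s=\big(\alpha'-\kappa_*^{-3/2}\sqrt{s-s_*}\big)^2+O(s^{-1/2}).$$
Letting $s\to\infty$ gives $\kappa_*=1$, then $\alpha'=0$, then $\alpha+s_*=0$. ∎

## 4. Tori

Let $G=\mathbb T_L$, so that $N=L^{D/3}$. We use two bounds from [4, §2.2]. First, $\beta(G)\le C/d$ for large $L$, where $C$ is absolute in the nearest-neighbour case and depends only on $D$ in the spread-out case. Second, the Fourier transform of $W$ satisfies $1-\widehat W(k)\ge c|k|^2$ on $[-\pi,\pi]^D$, with $c=c(\mathbb L)>0$.

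Thus $t(G)=O(L^2)=o(N)$, and Theorem 3 applies. We write $E_L,\kappa_L$ for its constants. By the choice of $\mathbb L$ we may take $\varepsilon$ below any given absolute constant. Constants $C,c$ may now depend on $\mathbb L$.

Let $\Gamma_{>T}$ be the part of the sum (8) coming from paths with more than $T$ vertices.

**Lemma 7.** *Let $x_0\le x\le3$. For $1\le T\le\chi$ and $r\in\{1,3\}$,*
$$(\Gamma_{>T}\,\Gamma^{r-1})(u,v)\le C\big(\chi^r/n+T^{\,r-D/2}\big).\tag{33}$$
*If $\chi\ge L^{1.9}$ and some coordinate of $z$ equals $L/2$, then*
$$\Gamma(0,z)\le C\chi/n+o(N^{-2}).\tag{34}$$

*Proof.* Let $\chi(x_*)=T$, and let $\Gamma_*$ be $\Gamma$ at $x_*$. A path with more than $T$ vertices can be cut at $D$ of its first $T$ vertices, repetitions allowed, in at least $cT^D$ ways. By Lemma 4,
$$\Gamma_{>T}\le CT^{-D}\Gamma_*^D\Gamma.$$
All these matrices are diagonal in the Fourier basis. By (16), the left side of (33) is at most
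$$\frac{C\chi^r}n+\frac Cn\sum_{k\ne0}(1+cT|k|^2)^{-D}|k|^{-2r}.$$
Comparison with an integral gives (33), since $D>2r$.

For (34) take $T=L^{1.9}$. Then $T^{1-D/2}=o(N^{-2})$, because $0.95(D-2)>2D/3$ for $D\ge7$. It remains to treat the paths with at most $T$ vertices. By Lemma 4 we may evaluate their weights at $x_*$.

Let $X(P)$ be the relevant coordinate of the displacement of the lift of $P$ to $\mathbb Z^D$. For small $\theta>0$ put
$$H(x)=\sum_{P\text{ from }0}\omega(P)\big(\cosh\theta X(P)-1\big).$$
Then $H(3)\le C\theta^2$. Apply (10), and cut $P$ at each of its vertices by (7). The displacement distributions are symmetric, so their $\cosh$-transforms multiply under convolution. This gives
$$-H'\le\frac{2\chi}g\Big(H+(1+C\theta^2)(\chi+H)^2-\chi^2\Big).$$
Divide by (24) and use $g^2\le1+O(\varepsilon^2)$. As long as $H\le\chi/100$, we obtain
$$\frac{dH}{d\chi}\le\Big(\frac{2.04}\chi+\frac2{\chi^2}\Big)H+C\theta^2,\qquad\text{and hence}\qquad H\le C\theta^2\chi^{2.04}.$$
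Choose $\theta=cT^{-0.52}$ with $c$ small. Then $H\le\chi/100$ persists on $[x_*,3]$. At $x_*$, the paths with $|X(P)|\ge L/2$ therefore have total weight at most $CT\exp(-cL^{0.012})=o(N^{-2})$. ∎

We next compare $\mathbb T_L$ with its cover $\mathbb T_{2L}$, whose quantities carry a tilde. The comparison amounts to an inclusion of Godsil's path trees [9]. Put $x_c=\lambda_c/\sqrt d$.

**Lemma 8.** *We have $x_1\le\tilde x_1\le x_c$, and $x_1\to x_c$ as $L\to\infty$. For $\tilde x_1<x\le3$,*
$$0\le\tilde g-g\le27\tilde\chi\sum_{z\in\{0,L\}^D\setminus\{0\}}\tilde\Gamma(0,z).\tag{35}$$

*Proof.* Write $g(Q)=g_q^{Q^-}$, and identify a path from $0$ in $\mathbb T_L$ with its lift. By (6),
$$1/g(Q)=x-d^{-1}\sum_P g(P),$$
where $P$ runs over the one-step extensions of $Q$. In the cover there are the same extensions and some extra ones, whose last vertex is congruent modulo $L$ to an earlier vertex.

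Downward induction gives $0<g(Q)\le\tilde g(Q)$ for $x>\tilde x_1$. So $g$ has no pole there, and $x_1\le\tilde x_1$. The same argument, with a large box of $\mathbb L$ in place of the cover, gives $x_1\le x_c$ for every $L$. Each finite induced subgraph of $\mathbb L$ is an induced subgraph of all large tori, so $x_1\to x_c$ by interlacing.

Subtracting the two recurrences and iterating gives
$$\tilde g-g\le\sum_{P\text{ extra}}\frac{\tilde\omega(P)}{\tilde g(P)}\le3\sum_{P\text{ extra}}\tilde\omega(P).$$
Now (35) follows from (12). ∎

*Proof of Theorem 4.* By (4), it suffices to show that $E_L=x_c+o(N^{-2})$ and that $\kappa_L$ converges.

*(i) The centring.* Let $x=\tilde x_0+s/N^2$ with $s>0$ fixed. By (24), (34) and (35), applied to the cover,
$$0\le N\big(\tilde g(x)-g(x)\big)\le C(\tilde\chi/N)^2+o(1)\le C/s+o(1).\tag{36}$$

Since $x_1\le\tilde x_1$, the quantity $N^2(\tilde x_0-x_0)$ is bounded below. Suppose it tends to infinity along a subsequence. Then $\chi(x)=o(N)$ by (24), so the increments of $Ng(x)$ in $s$ tend to zero. Those of $N\tilde g(x)$ have a limit which is unbounded in $s$, by (30). This contradicts (36). Hence $N^2(\tilde x_0-x_0)$ is bounded.

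Pass to a subsequence along which the rescaled polynomials of both tori converge, and
$$\kappa_L\to\kappa_*,\quad \kappa_{2L}\to\tilde\kappa_*,\quad N^2(E_L-\tilde x_0)\to s_*,\quad N^2(E_{2L}-\tilde x_0)\to\tilde s_*.$$
The square root in (32) is unchanged when $N$ is replaced by a constant multiple in the scalings of both $m$ and $s$. So (36) gives
$$\kappa_*^{-3/2}\sqrt{s-s_*}-\tilde\kappa_*^{-3/2}\sqrt{s-\tilde s_*}=\text{const}+O(1/s).$$
Expanding at infinity, we find $\kappa_*=\tilde\kappa_*$ and $s_*=\tilde s_*$. Thus $E_{2L}-E_L=o(L^{-2D/3})$. Sum this over $L,2L,4L,\dots$. Since $E_L\to x_c$ by Lemma 8, we obtain $E_L=x_c+o(L^{-2D/3})$.

*(ii) The scale.* Call a sequence of pairs $(L,x)$ *admissible* if $L\to\infty$, $\chi\to\infty$ and $\chi/N\to0$. We claim that $\Psi=-\chi'/(2\chi^3)$ converges along every admissible sequence. Since two admissible sequences can be interlaced, the limit $\Psi_\infty$ is then the same for all of them.

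Along an admissible sequence $x\to x_c$. Fix a finite $A\subset\mathbb Z^D$ and $v\notin A$. By interlacing, $g^A_v$ is the Stieltjes transform of a probability measure on $[-x_c,x_c]$. By (6), each of its moments is independent of $L$ for large $L$. So $g_v^A(x')$ converges for each fixed $x'\in(x_c,3]$. By (24),
$$0\le g_v^A(x)-g_v^A(x')\le\int_x^{x'}\chi\le C\sqrt{x'-x}.$$
Hence $g_v^A(x)$ converges too, and so does each $b(A,Q)$. Call its limit $b_\infty(A,Q)$.

Let $\Omega(A,y)$ be the difference between the upper and lower limits of $\chi_y^A/\chi$. Then $\Omega(A,y)\le|A|$. Sum (13) over $z$ with $B=\emptyset$, and divide by $\chi$. By (27) the resulting series converges uniformly, so
$$\Omega(A,y)\le\sum_Qb_\infty(A,Q)\,\Omega(Q^-,q).$$
Iterating with (27) gives $\Omega(A,y)\le2^{-k}|A|$ for all $k$. Therefore $\chi_y^A/\chi$ converges.

Reversing and translating the path in (26), we have
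$$\Psi=\mathbf E\Big[(\chi_0^{Q\setminus\{0\}}/\chi)^2\,(g_0^{Q\setminus\{0\}})^{-3}\Big],$$
where $Q$ starts at $0$ and $\mathbf E$ is taken at $x$. Replace $Q$ by its first $T$ vertices. By (15), (7) and (33), this changes $\Psi$ by at most
$$C(\Gamma_{>T}\Gamma^2)(0,0)\le CT^{3-D/2}+o(1).$$
For fixed $T$ the truncated expectation converges. Indeed, it is a finite sum, shorter paths have probability tending to zero, and the probability of beginning with a given path $Q$ is $\sigma(Q)\chi_q^{Q^-}/\chi$. Letting $T\to\infty$ proves the claim.

Now take a subsequence along which $\kappa_L\to\kappa_*$ and $m_n\to m$. For fixed $s$,
$$\Psi(x(s))\to-\frac{m''(s)}{2m'(s)^3}.$$
By the asymptotics of the Airy function, the right side tends to $\kappa_*^3$ as $s\to\infty$. Letting $s$ grow slowly enough with $L$ gives an admissible sequence, so $\kappa_*^3=\Psi_\infty$. Hence $\kappa_L$ converges, and (5) holds with $K=\sqrt d\,\Psi_\infty^{1/3}$. ∎

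## References

1. M. Abért, P. Csikvári, P. Frenkel, G. Kun, *Matchings in Benjamini–Schramm convergent graph sequences*, arXiv:1405.3271.
2. M. Abért, P. Csikvári, T. Hubai, *Matching measure, Benjamini–Schramm convergence and the monomer-dimer free energy*, arXiv:1405.6740.
3. A. Blanc-Renaudie, A. Nachmias, *Critical percolation on the discrete torus in high dimensions*, arXiv:2512.19672.
4. C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade, J. Spencer, *Random subgraphs of finite graphs: II. The lace expansion and the triangle condition*, Ann. Probab. 33 (2005), 1886–1944; arXiv:math/0401070.
5. D. Brydges, T. Spencer, *Self-avoiding walk in 5 or more dimensions*, Comm. Math. Phys. 97 (1985), 125–148.
6. P. Butera, M. Pernici, *Yang-Lee edge singularities from extended activity expansions of the dimer density for bipartite lattices of dimensionality $2\le d\le7$*, arXiv:1206.0872.
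7. M. E. Fisher, *Yang–Lee edge singularity and $\phi^3$ field theory*, Phys. Rev. Lett. 40 (1978), 1610–1613.
8. P. E. Frenkel, *Convergence of graphs with intermediate density*, arXiv:1602.05937.
9. C. D. Godsil, *Algebraic Combinatorics*, Chapman and Hall, 1993.
10. T. Hara, G. Slade, *Mean-field critical behaviour for percolation in high dimensions*, Comm. Math. Phys. 128 (1990), 333–391.
11. O. J. Heilmann, E. H. Lieb, *Theory of monomer-dimer systems*, Comm. Math. Phys. 25 (1972), 190–232.
12. I. Krasikov, *On extreme zeros of classical orthogonal polynomials*, J. Comput. Appl. Math. 193 (2006), 168–182.
13. D. A. Kurtze, M. E. Fisher, *Yang–Lee edge singularities at high temperatures*, Phys. Rev. B 20 (1979), 2785–2796.
14. S. Li, T. Hu, D. Wang, *Plancherel–Rotach asymptotics of unitary Hermite polynomials and distribution of Lee–Yang zeros of Curie-Weiss model*, arXiv:2612.00653.
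15. Y. Liu, J. Park, G. Slade, *Universal finite-size scaling in high-dimensional critical phenomena*, arXiv:2412.08814.
16. J. Park, *Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$*, arXiv:2511.06321.
17. G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.
18. C. A. Tracy, H. Widom, *Level-spacing distributions and the Airy kernel*, Comm. Math. Phys. 159 (1994), 151–174.
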